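\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\n}{\vec{n}}
\newcommand{\step}[1]{\medskip\noindent\underline{\bf #1}\newline}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\title{Chen-Gackstatter bubbling and minimal surfaces with planar ends.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in every genus, the least number of ends of a non-flat, orientable, complete minimal surface of $\R^3$ with embedded planar ends is four. We build such surfaces with $n$ ends for every genus and every $n\ge4$ other than $5$ and $7$, by exchanging the Enneper bubble of a degenerating family of minimal spheres for a bubble of Chen-Gackstatter type. Three ends are excluded by counting triple points, once we have proven a conjecture of J. Hirsch and E. M\"ader-Baumdicker: the normals at the ends span $\R^3$.
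\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed connected surface and $\Psi:\Sigma\setminus\{p_1,\dots,p_n\}\to\R^3$ a complete minimal immersion of finite total curvature. Its Gauss map $\n$, defined up to sign, has a limit $\n_j$ at each puncture. The end $p_j$ is \emph{embedded and planar} if $\Psi$ is, near $p_j$, the graph of a function $u$ over the exterior of a disk in $\n_j^\perp$, with
\begin{equation}\label{planar}
u=c_j+O(\rho^{-1}),\qquad \nabla u=O(\rho^{-2}),
\end{equation}
where $\rho$ is the distance to the origin. Equivalently, in a conformal chart, $\Psi_z\,dz$ has a double pole without residue at $p_j$. When this holds at every end we say that $\Psi$ \emph{has $n$ planar ends}. The only flat example is the plane, with $n=1$.

These surfaces owe much of their interest to the Willmore energy of an immersion $\Phi:\Sigma\to\R^3$,
$$W(\Phi)=\int_\Sigma H^2\,d\mathrm{vol},$$
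where $H$ is the mean curvature. R. Bryant showed in \cite{Br84} that the inverse $\Phi$ of $\Psi$, with respect to a point off the surface, extends to a smooth Willmore immersion of $\Sigma$. It has energy $4\pi n$, and the $n$ punctures are sent to a single point, at which the normals are the $\n_j$. On the other hand P. Li and S.-T. Yau \cite{LY} proved that a point of multiplicity $n$ forces $W\ge4\pi n$, and equality holds exactly for inverses of minimal surfaces with $n$ planar ends (see R. Kusner's \cite{Ku}).

A basic question is then to know how many planar ends a surface of given genus can have. For spheres the answer is complete (see \cite{Br84,Br88,Ku,KS,PX}):

\begin{theo}\label{spheres}
There exists a minimal sphere with $n\ge2$ planar ends if and only if $n\notin\{2,3,5,7\}$.
\end{theo}

Two planar ends are impossible in any genus, by R. Schoen's characterization of the catenoid \cite{Sch}. Tori with four planar ends were found by C. Costa \cite{Co} and by R. Kusner and N. Schmitt \cite{KS}, and tori with more ends were studied in \cite{Sh,BT}. Three ends are excluded for tori in \cite{KS}, through a computation with elliptic functions. They do occur on the projective plane \cite{Br88,Ku}, and the corresponding problem in $\R^4$ is the subject of recent work by J. Lee and E. Yeon \cite{LYe}. As far as we know, in genus at least two neither the case of three ends nor that of four had been decided, and we are not aware of any published orientable example.

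Our first result concerns the position of the ends. J. Hirsch and E. M\"ader-Baumdicker bounded the Willmore index of $\Phi$ by $n-\dim\mathrm{span}(\n_1,\dots,\n_n)$, and conjectured that this dimension is always three (conjecture 1.3 of \cite{HM}). They checked it for spheres with four ends, and for all spheres it follows from their later work with R. Kusner \cite{HKM}. It holds without restriction on the topology:

\begin{theo}\label{normals}
Let $\Psi$ be a non-flat minimal immersion with $n$ planar ends. Then $\n_1,\dots,\n_n$ span $\R^3$.
\end{theo}

For $n=3$ this says that the triple point of $\Phi$ is transverse. It can thus be counted by T. Banchoff's formula \cite{Ba}, which R. Kusner had used in \cite{Ku} to bound the energy of projective planes from below.

\begin{theo}\label{three}
If $\Sigma$ carries a minimal immersion with three planar ends, then its Euler characteristic is odd. In particular $\Sigma$ is not orientable.
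\end{theo}

For existence, we start from an idea of N. Marque. In \cite{Ma} he made a family of minimal spheres with four planar ends degenerate, and showed that an Enneper surface is then blown on a branch point of multiplicity three. He also noted that the Chen-Gackstatter torus \cite{CG} has the same end as the Enneper surface. He considered this torus, once inverted, as a possible support for an Enneper bubble, and found an obstruction. We use it instead \emph{as the bubble}, along with its analogues of higher genus \cite{Sa,WW}. Since the rest of the surface sees only the end of the bubble, the latter can carry as many handles as we wish, and the number of planar ends does not change.

\begin{theo}\label{existence}
For every $g\ge0$ and every $n\ge4$ with $n\neq5,7$, there exists an orientable minimal surface of genus $g$ in $\R^3$ with $n$ planar ends.
\end{theo}

Every number of ends allowed by theorem \ref{spheres} thus occurs in every genus. Two difficulties must be met. The conditions at the ends must survive the exchange of bubbles, which we obtain from a transversality property that turns out to be automatic. The periods of the bubble must also be closed again after gluing. The surfaces of K. Sato \cite{Sa} and of M. Weber and M. Wolf \cite{WW} are obtained under a symmetry that our families lack, and we do not know whether they are non-degenerate. We will instead show that their period problem, without this symmetry, has non-zero degree.

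Together these results determine the least number of ends.

\begin{theo}\label{least}
Let $\Sigma$ be a closed orientable surface of any genus.
\begin{enumerate}
\item The least number of ends of a non-flat minimal immersion with planar ends on $\Sigma$ is four.
\item Any immersion $\Phi:\Sigma\to\R^3$ with a triple point satisfies $W(\Phi)>12\pi$.
\item There exists a Willmore immersion $\Phi:\Sigma\to\R^3$ with a quadruple point, of energy $16\pi$ and of Willmore index at most one.
\end{enumerate}
\end{theo}
\begin{proof}
Theorem \ref{normals} excludes $n\le2$, theorem \ref{three} excludes $n=3$, and theorem \ref{existence} provides $n=4$. The second statement follows from the equality case in the Li-Yau inequality. For the third we invert a surface with four planar ends, and insert theorem \ref{normals} in the index bound of \cite{HM} recalled above.
\end{proof}

We do not decide the cases $n=5$ and $n=7$ in positive genus. Our construction needs a sphere with the same number of ends, and there is none for these two values.

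Theorems \ref{normals} and \ref{three} are proven in section \ref{sec2}. Section \ref{sec3} sets up the Weierstrass data and deals with the conditions at the ends. Section \ref{sec4} studies the period problem on the bubble, and section \ref{sec5} concludes the proof of theorem \ref{existence}. Two explicit spheres are given in the appendix.

\section{Proofs of theorems \ref{normals} and \ref{three}}\label{sec2}

\subsection{Proof of theorem \ref{normals}}
\begin{proof}
Assume that a unit vector $e$ is orthogonal to all the $\n_j$, and consider the linear vector field
$$Y(X)=X-2\langle X,e\rangle e,\qquad X\in\R^3.$$
Its tangential divergence along $\Psi$ is $2-2\left(1-\langle\n,e\rangle^2\right)=2\langle\n,e\rangle^2$. Let $\Sigma_\rho$ be the compact surface obtained by cutting each end along the graph of $u$ over the circle of radius $\rho$, and let $\nu$ be its outer conormal. Since $\Psi$ is minimal, the first variation formula gives
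\begin{equation}\label{firstvar}
2\int_{\Sigma_\rho}\langle\n,e\rangle^2\,d\mathrm{vol}=\int_{\partial\Sigma_\rho}\langle Y,\nu\rangle\,ds.
\end{equation}
On the $j$-th boundary curve we write $\Psi=\rho\,w+u\,\n_j$, where $w=w(\theta)$ runs over the unit circle of $\n_j^\perp$. This plane contains $e$, so that, with \eqref{planar},
$$Y=\rho\left(w-2\langle w,e\rangle e\right)+u\,\n_j,\qquad \nu=w+u_\rho\,\n_j+O(\rho^{-4}),\qquad ds=\rho\left(1+O(\rho^{-4})\right)d\theta.$$
The contribution of this curve to \eqref{firstvar} is then
$$\rho^2\int_0^{2\pi}\left(1-2\langle w,e\rangle^2\right)d\theta+O(\rho^{-1})=O(\rho^{-1}).$$
Letting $\rho\to\infty$ yields $\langle\n,e\rangle\equiv0$. The Gauss map of a minimal surface is either open or constant. Hence it is constant and $\Psi$ is flat, a contradiction.
\end{proof}

\subsection{Proof of theorem \ref{three}}
\begin{proof}
We will use the following theorem from \cite{Ba}: the number of triple points of a generic immersion of a closed surface $\Sigma$ in $\R^3$ is congruent to $\chi(\Sigma)$ modulo $2$.

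\step{Step 1: $\Psi$ has no triple point}
Let $X_0\in\R^3$ have $k\ge3$ preimages. By the monotonicity formula, the area of $\Psi^{-1}(B_\rho(X_0))$ divided by $\pi\rho^2$ is non-decreasing. It tends to $k$ as $\rho\to0$ and to $3$ as $\rho\to\infty$, so it is constant. This forces $\langle\Psi-X_0,\n\rangle\equiv0$. Then $\Psi$ is a minimal cone, hence flat, which is impossible with three ends. This observation is already in \cite{Ku}.

\step{Step 2: Counting}
Let $\Phi:\Sigma\to\R^3$ be the inverse of $\Psi$ with respect to a point off the surface. By step 1, the only triple of distinct points with a common image under $\Phi$ is $\{p_1,p_2,p_3\}$. By theorem \ref{normals} the normals at these points are linearly independent. In other words, the map
$$(q_1,q_2,q_3)\mapsto\left(\Phi(q_1)-\Phi(q_2),\ \Phi(q_1)-\Phi(q_3)\right)\in\R^6$$
has an invertible differential at $(p_1,p_2,p_3)$.

Let $\Phi'$ be a generic immersion, $C^1$-close to $\Phi$. It is injective on all balls of a fixed small radius, so its triples stay away from the diagonals of $\Sigma^3$. By compactness they lie close to $(p_1,p_2,p_3)$, up to ordering, and the inverse function theorem shows that there is exactly one. Thus $\Phi'$ has a single triple point, and $\chi(\Sigma)$ is odd.
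\end{proof}

\section{Setting for the proof of theorem \ref{existence}}\label{sec3}

\subsection{Weierstrass data}
Given $g\ge0$ and real numbers $\alpha=(\alpha_0<\dots<\alpha_{2g})$ we set
\begin{equation}\label{defR}
R_\alpha(x)=\prod_{k=0}^{2g}(x-\alpha_k)^{(-1)^k},\qquad d_\alpha(x)=\frac{R_\alpha'(x)}{4R_\alpha(x)}=\frac14\sum_{k=0}^{2g}\frac{(-1)^k}{x-\alpha_k},
\end{equation}
and $I_k=(\alpha_{k-1},\alpha_k)$ for $1\le k\le2g$. The closed Riemann surface $\Sigma_\alpha$ defined by $y^2=R_\alpha(x)$ is a double cover of the $x$-sphere, branched over the $\alpha_k$ and $\infty$. It has genus $g$.

We write $n=2m+\iota$ with $m\ge2$ and $\iota\in\{0,1\}$. The ends will lie over distinct points $b_1,\dots,b_m\in\C\setminus[\alpha_0,\alpha_{2g}]$, and also over $\infty$ if $\iota=1$. As in \cite{Br88,KS}, their planarity is a linear condition. Let $N(b,\alpha)$ be the matrix with entries
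$$N_{ii}=d_\alpha(b_i),\qquad N_{ij}=\frac1{b_i-b_j}\quad(1\le i\ne j\le m),$$
completed when $\iota=1$ by a row $N_{0j}=-1$. To $a\in\C^m$ and $v\in\C^{m+\iota}$ we associate
$$B(x)=\prod_{i=1}^m(x-b_i),\qquad\psi(x)=\sum_{i=1}^m\frac{a_i}{x-b_i},\qquad\varphi(x)=v_0+\sum_{i=1}^m\frac{v_i}{x-b_i},$$
with $v_0=0$ if $\iota=0$. Expanding at $b_i$, one finds:
\begin{itemize}
\item $Na=0$ if and only if the Laurent series of $R_\alpha^{1/4}\psi$ at each $b_i$ has no constant term, and $\psi=O(x^{-1-\iota})$ at infinity;
\item $N^Tv=0$ if and only if the Laurent series of $R_\alpha^{-1/4}\varphi$ at each $b_i$ has no constant term.
\end{itemize}
We call $(b,a,v)$ \emph{admissible for $\alpha$} if the following hypotheses hold:
\begin{enumerate}
\item\label{h1} $B$, $\psi$ and $\varphi$ have real coefficients.
\item\label{h2} $\ker N=\C a$ with $a\neq0$, and $N^Tv=0$.
\item\label{h3} The polynomials $B\psi$ and $B\varphi$ have no common zero, and neither vanishes on $[\alpha_0,\alpha_{2g}]$. Moreover $\deg B\psi=m-1$ if $\iota=0$, while $\deg B\varphi=m$ if $\iota=1$.
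\end{enumerate}
Hypothesis \ref{h3} is an open condition, since the polynomial of prescribed degree has the largest degree available to it.

\begin{lem}\label{weier}
Let $(b,a,v)$ be admissible for $\alpha$, and let $\lambda>0$ satisfy
\begin{equation}\label{periods}
\lambda^2\int_{I_k}|R_\alpha|^{1/2}\psi^2\,dx=\int_{I_k}|R_\alpha|^{-1/2}\varphi^2\,dx,\qquad1\le k\le2g.
\end{equation}
Set $\omega_1=\lambda\,y\,\psi^2dx$, $\omega_2=\lambda^{-1}y^{-1}\varphi^2dx$ and $\omega_3=\psi\varphi\,dx$. Then
\begin{equation}\label{defPsi}
\Psi=\Re\int\left(\omega_2-\omega_1,\ i(\omega_2+\omega_1),\ 2\omega_3\right)
\end{equation}
is a minimal immersion with $n$ planar ends on $\Sigma_\alpha$.
\end{lem}
\begin{proof}
Since $\omega_1\omega_2=\omega_3^2$, formula \eqref{defPsi} defines locally a conformal minimal immersion wherever the forms are holomorphic and $(\omega_1,\omega_2)\ne0$.

\step{Step 1: Regular points and ends}
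Over a finite point other than the $\alpha_k$ and the $b_i$, hypothesis \ref{h3} ensures that $(\omega_1,\omega_2)\neq0$. Over $\alpha_k$ the three forms are holomorphic, and $\omega_2\neq0$ if $k$ is even, while $\omega_1\neq0$ if $k$ is odd.

At the two points over $b_i$, each form is a product of two series with at most a simple pole and no constant term. It has thus at most a double pole, and no residue. As $(a_i,v_i)\ne0$ by hypothesis \ref{h3}, we get $2m$ embedded planar ends.

Over $\infty$ we use the coordinate $t=x^{-1/2}$. If $\iota=0$ the forms are holomorphic and $\omega_1\ne0$. If $\iota=1$, then $\omega_1$ and $\omega_3$ are holomorphic and $\omega_2$ has a double pole. It has no residue, since $\omega_2$ changes sign under $t\mapsto-t$. This is one more embedded planar end.

\step{Step 2: Periods}
The form $\omega_3$ is a rational differential in $x$ without residues, so it is exact. Further
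$$\Psi_1+i\Psi_2=\overline{\int\omega_2}-\int\omega_1.$$
The homology of $\Sigma_\alpha$ is generated by the $2g$ cycles lying over the intervals $I_k$. On $I_k$ one has $y=\sigma|R_\alpha|^{1/2}$ and $y^{-1}=\bar\sigma|R_\alpha|^{-1/2}$ for a constant $\sigma\in\{\pm1,\pm i\}$, while $\psi$ and $\varphi$ are real. Hence \eqref{periods} states that $\Psi$ has no period along these cycles.
\end{proof}

\subsection{Stability of the conditions at the ends}
We call \emph{model with $n$ ends} an admissible triple for $g=0$ and $\alpha_0=0$. Then $d_0(x)=\frac1{4x}$, there is no condition \eqref{periods}, and $\lambda$ is the free parameter of F. J. L\'opez and A. Ros \cite{LR}.

Given a model, complex conjugation permutes the $b_i$. We say that a vector or a matrix is \emph{real} if applying this permutation to its indices (the index $0$ being fixed) conjugates its entries. Hypothesis \ref{h1} then means that $b$, $a$ and $v$ are real, and $N(b,\alpha)$ is real whenever $b$ is.

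\begin{lem}\label{stable}
Let $(b^0,a^0,v^0)$ be a model. Let $\widetilde N(b,s)$ be a smooth family of real matrices, defined for real $b$ near $b^0$ and for $s$ near $0$ in some $\R^q$, with $\widetilde N(b,0)=N(b,0)$. Then for small $s$ there exist real $b(s)$, $a(s)$, $v(s)$, continuous in $s$ and equal to $b^0$, $a^0$, $v^0$ at $s=0$, such that
$$\ker\widetilde N(b(s),s)=\C a(s),\qquad\widetilde N(b(s),s)^Tv(s)=0.$$
\end{lem}
\begin{proof}
\step{Step 1: Transversality}
We claim that the holomorphic map $(b,a)\mapsto N(b,0)a$ is a submersion at $(b^0,a^0)$. We drop the superscripts and write $d=d_0$. Let $v$ be any vector annihilating the image of the differential, so that
$$N^Tv=0,\qquad\partial_{b_i}\left(v^TNa\right)=0\quad(1\le i\le m).$$
With $\psi$ and $\varphi$ associated to $a$ and to this $v$, we consider the rational function
$$\Theta=\psi'\varphi-\psi\varphi'+2d\,\psi\varphi.$$
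Setting $\xi=x-b_i$, the equations $Na=0$ and $N^Tv=0$ give
$$\psi=\frac{a_i}\xi-d(b_i)a_i-\xi\sum_{j\ne i}\frac{a_j}{(b_i-b_j)^2}+O(\xi^2),\qquad
\varphi=\frac{v_i}\xi+d(b_i)v_i-\xi\sum_{j\ne i}\frac{v_j}{(b_i-b_j)^2}+O(\xi^2).$$
The terms in $\xi^{-3}$ and $\xi^{-2}$ cancel in $\Theta$, and its residue at $b_i$ is
$$2\left(d'(b_i)a_iv_i-\sum_{j\neq i}\frac{v_ia_j-v_ja_i}{(b_i-b_j)^2}\right)=2\,\partial_{b_i}\left(v^TNa\right)=0.$$
Thus $\Theta$ has at most one pole, which is simple and located at $0$. At infinity $\psi=O(x^{-1-\iota})$ and $\varphi=O(x^{-1+\iota})$, so $\Theta=O(x^{-3})$. Hence $\Theta\equiv0$, which means that the rational function $\varphi/\psi$ is a constant multiple of $x^{1/2}$. This forces $\varphi=0$, that is $v=0$, and proves the claim.

\step{Step 2: Conclusion}
The map of step 1 preserves the real structures, so its restriction to real $(b,a)$ is a submersion onto the real vectors. The implicit function theorem yields real $b(s)$ and $a(s)$ with $\widetilde N(b(s),s)a(s)=0$. This matrix has rank at least $m-1$ by semicontinuity, hence exactly $m-1$. The kernels of the transposed matrices then have constant dimension and vary continuously, so $v^0$ extends to a continuous real $v(s)$.
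\end{proof}

\subsection{Existence of models}
\begin{lem}\label{models}
There exists a model with $n$ ends for every $n\ge4$ with $n\neq5,7$.
\end{lem}
\begin{proof}
Models with $4$ and $9$ ends are given in the appendix. It is thus enough to pass from $n$ to $n+2$, which we do by adding a point $b_{m+1}=\delta$, with $\delta>0$ small. The new matrix is
$$N'=\begin{pmatrix}N(b,0)&c\\ c'^{\,T}&\frac1{4\delta}\end{pmatrix},\qquad c_i=\frac1{b_i-\delta},\quad c'_i=\frac1{\delta-b_i}\quad(1\le i\le m),$$
with $c_0=-1$ if $\iota=1$. The kernels of $N'$ and $N'^T$ are identified, by dropping the last entry, with those of the Schur complement $\widetilde N(b,\delta)=N(b,0)-4\delta\,c\,c'^{\,T}$ and of its transpose.

We apply lemma \ref{stable} to $\widetilde N$. Let $\widetilde\psi$ and $\widetilde\varphi$ be associated to $b(\delta)$, $a(\delta)$ and $v(\delta)$. They converge to the functions $\psi$ and $\varphi$ of the initial model as $\delta\to0$. Restoring the last entries gives
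$$\psi^\delta(x)=\widetilde\psi(x)-\frac{4\delta\,\widetilde\psi(\delta)}{x-\delta},\qquad\varphi^\delta(x)=\widetilde\varphi(x)+\frac{4\delta\,\widetilde\varphi(\delta)}{x-\delta},$$
and hypotheses \ref{h1} and \ref{h2} hold.

We check hypothesis \ref{h3}. The new numerators converge to $xB\psi$ and $xB\varphi$. This gives the condition on the degree, and excludes common zeros outside any fixed disk around $0$. Since $\psi(0)\varphi(0)\neq0$, in a small enough disk a zero of the first numerator has $(x-\delta)/\delta$ close to $4$, while a zero of the second has $(x-\delta)/\delta$ close to $-4$. There is thus no common zero. Finally $\psi^\delta(0)\to5\psi(0)$ and $\varphi^\delta(0)\to-3\varphi(0)$, which are not zero.
\end{proof}

\section{The period problem on the bubble}\label{sec4}
Let $g\geq1$. We name the zeros of $R_\alpha$ by $z_i=\alpha_{2i}$ and its poles by $q_i=\alpha_{2i-1}$. We fix $z_0=0$ and take as coordinates the lengths
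$$l_i=q_i-z_{i-1},\qquad r_i=z_i-q_i,\qquad1\le i\le g,$$
so that $\alpha=\alpha(l,r)$ with $(l,r)\in(0,\infty)^{2g}$. Let
$$f(s)=s^{1/2}-s^{-1/2},\qquad F_k(l,r)=\frac1{|I_k|}\int_{I_k}f\left(|R_\alpha|\right)dx\quad(1\le k\le2g).$$
The equation $F=0$ is the period problem for the forms $(y\,dx,\ y^{-1}dx,\ dx)$. Its solutions are minimal surfaces of genus $g$ with a single end, of Enneper type. Solutions invariant under a reflection of the real line are the surfaces of \cite{CG,Sa,WW}. We need the following stable form of existence, whose proof does not rely on these works.

\begin{theo}\label{degree}
There exists an open box $U$, with compact closure in $(0,\infty)^{2g}$, such that $F\neq0$ on $\partial U$ and $\deg(F,U,0)\neq0$.
\end{theo}
\begin{proof}
\step{Step 1: A homotopy which decouples the handles}
For $t\in[0,1]$ and $x\in(z_{i-1},z_i)$ we set
$$h_i^-(x)=(x-z_{i-1})\prod_{j<i}\left(\frac{x-z_{j-1}}{x-q_j}\right)^t,\qquad h_i^+(x)=(z_i-x)\prod_{j>i}\left(\frac{z_j-x}{q_j-x}\right)^t,$$
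and
$$\rho_i(x)=\frac{h_i^-(x)\,h_i^+(x)}{|x-q_i|}.$$
For $t=1$ one has $\rho_i=|R_\alpha|$. We define
$$F^t_{2i-1}=\int_0^1f\left(\rho_i(z_{i-1}+\theta l_i)\right)d\theta,\qquad F^t_{2i}=\int_0^1f\left(\rho_i(z_i-\theta r_i)\right)d\theta.$$
The integrands are locally uniformly $O\left(\theta^{-1/2}+(1-\theta)^{-1/2}\right)$. Hence $F^t$ is continuous in $(t,l,r)$, and $F^1=F$. The whole system is symmetric under reversing the real line, which exchanges the roles of $l$ and $r$.

We will use three facts.
\begin{enumerate}
\item[(a)] The quotient $h_i^-(x)/(x-z_{i-1})$ is at least $1$ and non-increasing. The quotient $h_i^+(x)/(z_i-x)$ is at least $1$ and non-decreasing.
\item[(b)] The function $h_i^-$ is increasing and $h_i^+$ is decreasing. Indeed the intervals $(z_{j-1},q_j)$, $j<i$, are disjoint and lie to the left of $z_{i-1}$, so that
$$\sum_{j<i}\left(\frac1{x-q_j}-\frac1{x-z_{j-1}}\right)<\frac1{x-z_{i-1}},$$
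and $(\ln h_i^-)'>0$. The case of $h_i^+$ is symmetric.
\item[(c)] The function $f$ is increasing and $f(1/s)=-f(s)$. Hence $\int_0^1f\left(\kappa\frac\theta{1-\theta}\right)d\theta$ has the sign of $\kappa-1$.
\end{enumerate}
In steps 2 to 4 we assume $F^t(l,r)=0$, and we bound $(l,r)$ in terms of $g$ only. We write $\mu_i=h_i^-(q_i)h_i^+(q_i)$, and $x=z_{i-1}+\theta l_i$ with $\theta\in(0,1)$.

\step{Step 2: Upper bounds}
By (a), $h_i^-(x)\ge\theta h_i^-(q_i)$, and by (b), $h_i^+(x)\ge h_i^+(q_i)$. Thus
$$\rho_i(x)\ge\frac{\mu_i}{l_i}\,\frac\theta{1-\theta}.$$
With (c), the equation $F^t_{2i-1}=0$ yields $\mu_i\le l_i$. Symmetrically $\mu_i\le r_i$. Since $\mu_i\ge l_ir_i$ by (a), we obtain
\begin{equation}\label{upper}
\mu_i\le\min(l_i,r_i),\qquad l_i\le1,\qquad r_i\le1.
\end{equation}

\step{Step 3: The lengths $l_i$ and $r_i$ are comparable}
We show by induction on $i$ that $l_i\le K_ir_i$, for constants $K_i$ depending only on $i$. Assume this for all $j<i$ and set $A=\prod_{j<i}(1+K_j)$, so that $A=1$ if $i=1$. For $j<i$,
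\begin{equation}\label{factor}
\frac{x-z_{j-1}}{x-q_j}=1+\frac{l_j}{x-q_j}\le1+\frac{l_j}{r_j}\le1+K_j.
\end{equation}
Hence $h_i^-(x)\le A\theta l_i\le A\theta h_i^-(q_i)$. Together with (b), and then with (a), this gives
$$h_i^-(x)\le\min(1,A\theta)\,h_i^-(q_i),\qquad h_i^+(x)\le\frac{r_i+(1-\theta)l_i}{r_i}\,h_i^+(q_i).$$
Using $\mu_i\le r_i$ from \eqref{upper}, we find
$$\rho_i(x)\le\min(1,A\theta)\left(1+\frac{r_i/l_i}{1-\theta}\right).$$
Consequently $0=F^t_{2i-1}\le\Lambda(r_i/l_i)$, where
$$\Lambda(s)=\int_0^1f\left(\min(1,A\theta)\left(1+\frac s{1-\theta}\right)\right)d\theta.$$
By dominated convergence $\Lambda$ is continuous at $0$, and $\Lambda(0)<0$. Thus $r_i/l_i$ is bounded below by a positive constant depending only on $A$, which closes the induction.

The symmetric induction, started at $i=g$, bounds $r_i/l_i$ from above. There is then a constant $K=K(g)$ such that
\begin{equation}\label{compare}
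K^{-1}\le l_i/r_i\le K,\qquad1\le i\le g.
\end{equation}

\step{Step 4: Lower bounds}
By \eqref{compare}, estimate \eqref{factor} and its symmetric counterpart,
$$\rho_i(x)\le(1+K)^g(l_i+r_i)\frac\theta{1-\theta}.$$
With (c) this yields $l_i+r_i\ge(1+K)^{-g}$. Combining with \eqref{upper} and \eqref{compare}, all the zeros of all the $F^t$ lie in a fixed compact subset of $(0,\infty)^{2g}$. We choose for $U$ an open box containing it, with compact closure. Then $\deg(F,U,0)=\deg(F^0,U,0)$.

\step{Step 5: The degree at $t=0$}
One has $F^0_{2i-1}=\gamma(l_i,r_i)$ and $F^0_{2i}=\gamma(r_i,l_i)$, where
$$\gamma(l,r)=\int_0^1f\left(\frac\theta{1-\theta}\left(r+(1-\theta)l\right)\right)d\theta.$$
This function is smooth, and differentiating under the integral shows that $\partial_2\gamma>\partial_1\gamma>0$ everywhere. The Jacobian of $(l,r)\mapsto(\gamma(l,r),\gamma(r,l))$ is then
$$\partial_1\gamma(l,r)\,\partial_1\gamma(r,l)-\partial_2\gamma(l,r)\,\partial_2\gamma(r,l)<0.$$
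All the zeros of $F^0$ are thus non-degenerate, with the same sign $(-1)^g$. There is at least one, since $\gamma(l,l)$ goes from $-\infty$ to $+\infty$ as $l$ describes $(0,\infty)$. Hence $\deg(F^0,U,0)\ne0$.
\end{proof}

\section{Proof of theorem \ref{existence}}\label{sec5}
\begin{proof}
We fix a model $(b^0,a^0,v^0)$ with $n$ ends, given by lemma \ref{models}. If $g=0$, lemma \ref{weier} applies directly. We now assume $g\ge1$, and take $U$ as in theorem \ref{degree}.

\step{Step 1: Inserting the bubble}
The last expression in \eqref{defR} defines $d_s$ for every $s\in\R^{2g+1}$, and at $s=0$ it reduces to $\frac1{4x}$. The matrix $N(b,s)$ is thus smooth near $(b^0,0)$. Lemma \ref{stable} provides triples $(b(s),a(s),v(s))$ satisfying hypotheses \ref{h1} and \ref{h2}.

We take $s=\varepsilon\alpha(l,r)$, with $(l,r)\in\overline U$ and $\varepsilon>0$. The associated functions $\psi$ and $\varphi$ depend continuously on $(l,r)$. As $\varepsilon\to0$ they converge to the functions $\psi^0$ and $\varphi^0$ of the model, uniformly in $(l,r)$, and the segment $[s_0,s_{2g}]$ shrinks to $0$. Hypothesis \ref{h3} being open, for $\varepsilon$ small enough the triple is admissible for $\varepsilon\alpha$, for all $(l,r)\in\overline U$.

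\step{Step 2: Closing the periods}
We choose
\begin{equation}\label{lambda}
\lambda^2=\frac{\varphi(0)^2}{\varepsilon\,\psi(0)^2}.
\end{equation}
Since $R_{\varepsilon\alpha}(\varepsilon x)=\varepsilon R_\alpha(x)$, the conditions \eqref{periods} for $\varepsilon\alpha$ read $G^\varepsilon(l,r)=0$, where
$$G^\varepsilon_k(l,r)=\frac1{|I_k|}\int_{I_k}\left(|R_\alpha(x)|^{1/2}\frac{\psi(\varepsilon x)^2}{\psi(0)^2}-|R_\alpha(x)|^{-1/2}\frac{\varphi(\varepsilon x)^2}{\varphi(0)^2}\right)dx.$$
The map $G^\varepsilon$ is continuous on $\overline U$, and converges uniformly to $F$ as $\varepsilon\to0$. By theorem \ref{degree}, for $\varepsilon$ small enough
$$\deg(G^\varepsilon,U,0)=\deg(F,U,0)\ne0,$$
so $G^\varepsilon$ vanishes at some point of $U$. Lemma \ref{weier} then gives a minimal immersion $\Psi^\varepsilon$ with $n$ planar ends on $\Sigma_{\varepsilon\alpha}$, which is orientable of genus $g$.
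\end{proof}

\begin{remark}
The two scales can be read on \eqref{defPsi} and \eqref{lambda}. Away from $x=0$ and from the ends, and up to translations, $\lambda^{-1}\Psi^\varepsilon$ converges to the branched cover of the horizontal plane given by $-\int x^{1/2}(\psi^0)^2dx$. In the coordinate $x^{1/2}$ this cover has a branch point of multiplicity three at the origin. In the chart $x/\varepsilon$, a subsequence of $\varepsilon^{-1}\Psi^\varepsilon$ converges, up to a similarity, to a surface with forms $(y\,dx,\ y^{-1}dx,\ dx)$ and $F=0$. For $g=0$ this bubble is an Enneper surface, as in \cite{Ma}. For $g\geq1$ it carries all the handles.
\end{remark}

\begin{remark}
Since $\Sigma_{\varepsilon\alpha}$ is biholomorphic to $\Sigma_\alpha$, one may also look at the family from the side of the handles. The $n$ planar ends then merge into the Enneper end. This does not conflict with the obstruction of \cite{Ma}, which concerns minimal bubbles. After inversion, the limit has energy $12\pi$, and the remaining $4\pi(n-3)$ concentrates at its branch point.
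\end{remark}

\appendix
\section{Appendix: the two initial models}
We give $B$ up to a constant factor. In both cases its roots are simple and non-zero, and are not roots of $B\psi$ or $B\varphi$. The vanishing of the constant terms in hypothesis \ref{h2} is then equivalent to the vanishing of the residues of $x^{1/2}\psi^2$ and $x^{-1/2}\varphi^2$, which we check by exhibiting primitives. Hypotheses \ref{h1} and \ref{h3} are read on the formulas. We claim no novelty for these spheres. The first is R. Kusner's version of the Morin surface \cite{Ku}, and spheres with nine ends go back to \cite{PX}.

\subsection{Four ends}
Here $m=2$, $\iota=0$ and
$$B=3x^2+6x-1,\qquad\psi=\frac{x-1}B,\qquad\varphi=\frac{3x+1}B.$$
One has
$$\left(\frac{x^{3/2}}B\right)'=-\frac32\,x^{1/2}\psi^2,\qquad\left(\frac{x^{1/2}}B\right)'=-\frac12\,x^{-1/2}\varphi^2.$$
The matrix $N$ is a non-zero $2\times2$ matrix, so its kernel is the line $\C a$.

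\subsection{Nine ends}
Here $m=4$, $\iota=1$ and
$$B=3x^4-30x^2-5,\qquad\psi=\frac{x^2-1}B,\qquad\varphi=\frac{x^4+20x^2-5}B.$$
One has $\psi=O(x^{-2})$ and
$$\left(\frac{x^{3/2}}B\right)'=-\frac{15}2\,x^{1/2}\psi^2,\qquad\left(\frac{x^{1/2}\left(x^4-30x^2-15\right)}B\right)'=\frac32\,x^{-1/2}\varphi^2.$$
It remains to see that $\ker N$ is a line. Let $\widehat\psi$ be associated to an element of $\ker N$, and set $x=z^2$. The form $x^{1/2}\widehat\psi^2dx$ has no residue, so it has an odd rational primitive in $z$. This primitive has at most simple poles at the eight roots of $B(z^2)$. It vanishes to order at least $3$ at $0$, and to order at least $5$ at $\infty$ because $\widehat\psi=O(x^{-2})$. It is therefore a multiple of $z^3/B(z^2)$, and $\widehat\psi$ is a multiple of $\psi$.

\end{document}
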